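# Rigidity fails for typical circle maps with several breaks

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rigidity problem for circle maps with breaks asks whether two maps with the same break sizes and the same typical, or bounded, combinatorics are $C^1$-conjugate. The answer is known to be yes for one break, and for several breaks with zero mean nonlinearity. We show that in general it is no. Take any two or more breaks of the same sign, however small. For almost every combinatorics there is a continuum of piecewise analytic maps whose mutual conjugacies are singular and not Hölder. Singular conjugacies also occur for combinatorics of periodic type. Finally, we give an explicit periodic point of renormalization with two breaks that is not hyperbolic.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. A *map with $N$ breaks* is an orientation-preserving homeomorphism $f$ of $\mathbb T$, with distinct points $b_1,\dots,b_N$, such that $f$ is a $C^3$ diffeomorphism on each closed arc between them and
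$$\kappa_i=\log\frac{f'(b_i+)}{f'(b_i-)}\neq0 .$$
Put $\kappa=\sum\kappa_i$. The mean nonlinearity $\int f''/f'$ equals $-\kappa$.

If the rotation number $\rho$ is irrational, Denjoy's theorem [He, Ch. VI] gives a conjugacy $h$ from $f$ to the rotation by $\rho$. The *signature* of $f$ is $(\rho,d)$, where $d=(h(b_i))_i\in\mathbb T^N$ is defined up to a common translation. "Almost every signature" refers to Lebesgue measure on $\mathbb T\times\mathbb T^N$. We say that a signature has *periodic type* if $\rho$ is a quadratic irrational and $d$ can be taken rational. Its renormalization combinatorics is then eventually periodic (cf. [BC]).

Two maps with the same $(\kappa_i)$ and the same signature are *break-equivalent*. They have a unique conjugacy matching their break points, which we call *the* conjugacy.

**Rigidity problem.** Is the conjugacy between break-equivalent maps smooth, at least for almost every signature, or for bounded combinatorics?

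### Previous results

* **One break.** Rigidity was proved for classes of rotation numbers by Khanin–Khmelev [KKh] and Khanin–Teplinsky [KT], and for almost every rotation number by Khanin, Kocić and Mazzeo [KK2, KKM]. It fails for some exceptional rotation numbers [KK1]. Renormalization has a hyperbolic horseshoe [KT, KY].
* **Several breaks, $\kappa=0$.** $C^1$ rigidity holds for bounded combinatorics (Cunha–Smania [CS]) and for almost every signature (Berk–Trujillo [BT]).
* **Several breaks, $\kappa\ne0$.** Renormalizations approach a $2N$-dimensional symplectic family of piecewise Möbius maps (Ghazouani–Khanin [GK]; see also [Te]). Goncharuk, Gorbovickis and Yampolsky [GGY2] proved hyperbolicity and $C^{1+\alpha}$ rigidity for bounded, separated combinatorics, when the breaks are small enough in terms of the combinatorics. They describe the problem as having been wide open, and consider it likely that hyperbolicity persists for large breaks.

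Singular conjugacies were known between maps that are *not* break-equivalent [DMS, AM].

### New results

**Theorem A.** *Let $\kappa_1,\dots,\kappa_N$ be nonzero reals with sum $\kappa\ne0$. Assume that at least two of them have the sign of $\kappa$.*

1. *For almost every signature there is a continuum of piecewise analytic maps with these breaks and this signature, no two of which are $C^1$-conjugate. The conjugacy between any two of them has a finite nonzero derivative at no point, so it is singular. It is not Hölder continuous with any exponent.*
2. *The same holds, except for the last sentence, for some signature of periodic type.*

The hypothesis holds whenever $N\ge2$ and all breaks have the same sign. In particular, the smallness threshold in [GGY2] cannot be made independent of the combinatorics. Together with [BT], Theorem A gives a sharp criterion.

**Corollary.** *If there are at least two breaks of each sign, then $C^1$ rigidity holds for almost every signature if and only if $\kappa=0$.*

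The second theorem shows that hyperbolicity does not persist for large breaks.

**Theorem B.** *Let $\kappa_1=\kappa_2=\log c$ with $c\ge1$. The branch $\mathcal R_c$ of renormalization defined in §6, acting on the four-dimensional family of piecewise Möbius maps, has a fixed point $P_c$ that is analytic in $c$ and is a rigid rotation for $c=1$. For every $c>7+4\sqrt3$, the derivative $D\mathcal R_c(P_c)$ has two non-real eigenvalues of modulus one, and $\mathcal R_c$ has two further fixed points.*

We do not settle the case where $N\ge2$, $\kappa\neq0$ and exactly one break has the sign of $\kappa$.

### Method

We start from the approach of [GGY1] to nonlinear interval exchanges. There, decay of the Schwarzian derivative reduces renormalization to Möbius maps, and solutions are continued from a case that is already understood. Theorem B carries out this continuation explicitly until hyperbolicity is lost.

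For Theorem A we continue in the positions of the breaks, and we use Brouwer degree in place of hyperbolicity. If $p/q$ approximates $\rho$ very well from the appropriate side, Lebesgue measure concentrates on a small part of each interval of invariant measure $1/q$. This effect was used in [KK3] to compute Hausdorff dimension. The Möbius property determines where the concentration can occur. We find break positions for which two different locations are possible. A degree argument shows that the location can be chosen freely at infinitely many scales without changing the signature.

Conjugating by $x\mapsto-x$ changes the signs of all $\kappa_i$ and of the signature. So **in §§2–5 we assume $\kappa>0$.**

## 2. A family of maps and three estimates

Put
$$\sigma(u)=\tfrac12-\{u\},\qquad \gamma(u)=\tfrac12\{u\}(1-\{u\}),\qquad V=\kappa+\sum|\kappa_i|.$$
Derivatives are right derivatives unless indicated. Thus $\gamma'=\sigma$, and $\gamma''=\delta_0-1$ as a distribution on $\mathbb T$. We identify measures on $\mathbb T$ with periodic measures on $\mathbb R$. We use the maximum norm on $\mathbb R^N$ and $\mathbb T^N$.

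Fix an irrational $\rho$. For $b\in\mathbb R^N$ define
$$f_b(x)=a(b)+\frac1{Z_b}\int_0^x\exp\Big(\sum_i\kappa_i\,\sigma(y-b_i)\Big)dy .$$
Here $Z_b$ is chosen so that $f_b(x+1)=f_b(x)+1$, and $a(b)$ so that the rotation number is $\rho$. The constant $a(b)$ is unique, since the rotation number is strictly increasing in $a$ at irrational values [KH, §11.1]. Hence $a(b)$ is continuous.

The function $\log f_b'$ jumps by $\kappa_i$ at $b_i$, and $f_b''/f_b'=-\kappa$ elsewhere. We allow break points to coincide, in which case their jumps add.

Let $h_b$ be the lifted conjugacy with $h_b\circ f_b=h_b+\rho$ and $h_b(0)=0$. Let $\varphi_b=h_b^{-1}$. The values $\varphi_b(k\rho+l)=f_b^k(0)+l$ are continuous in $b$, and the points $k\rho+l$ are dense. By monotonicity, $\varphi_b$ and $h_b$ depend continuously on $b$ in the uniform norm. They are also $\mathbb Z^N$-periodic in $b$.

Therefore
$$\Sigma:\mathbb R^N\to\mathbb R^N,\qquad \Sigma(b)=(h_b(b_i))_i,$$
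is continuous. Since $h_b$ fixes the integers, $|\Sigma(b)-b|\le1$.

A **level** consists of $\rho$, $b$ and coprime integers $p,q$ with $q\geq1$, such that
$$\theta:=q\rho-p>0,\qquad m:=\frac1{q\theta}\ge2 .$$
Given a level, we drop the index $b$ and put
$$g=f^q-p,\qquad \lambda=d\varphi,\qquad t=q\Sigma(b)\in\mathbb T^N,\qquad \Delta=\max_s\lambda([s,s+1/q]).$$
Note that $g(\varphi(s))=\varphi(s+\theta)$. Let $\nu$ be the image of Lebesgue measure under $qh:\mathbb T\to\mathbb T$. It has no atoms, and for every interval $A$,
$$\nu(A)=\sum_{l=0}^{q-1}\lambda\big((A+l)/q\big).$$

For any $t\in\mathbb T^N$ and any probability measure $\nu$ on $\mathbb T$, define
$$G_t(u)=\sum_i\kappa_i\gamma(u-t_i),\qquad H_{t,\nu}(u)=G_t(u)-\kappa\int\gamma(u-y)\,d\nu(y).$$
The function $H=H_{t,\nu}$ is $V/2$-Lipschitz, and
$$H''=\sum_i\kappa_i\delta_{t_i}-\kappa\nu. \tag{1}$$
So $|H''|\le\xi:=\sum|\kappa_i|\delta_{t_i}+\kappa\nu$, a measure of mass $V$.

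The next three lemmas hold for every level. Put $L(s)=\log g'(\varphi(s))$.

**Lemma 1.** $|L(s)-H'(qs)|\le\xi\big((qs,qs+1/m]\big)$.

*Proof.* Let $\psi=\log f'\circ\varphi$. Since $\psi$ is Riemann integrable, $\frac1n\log(f^n)'\to\int_0^1\psi$ uniformly. Since $\int_0^1(f^n)'=1$, it follows that $\int_0^1\psi=0$. Also $d\psi=\sum\kappa_i\delta_{h(b_i)}-\kappa\lambda$. Hence
$$\psi(s)=\sum_i\kappa_i\sigma(s-h(b_i))-\kappa\int_{\mathbb T}\sigma(s-y)\,d\lambda(y),$$
because both sides are right-continuous with the same derivative and the same mean.

The identity $\sum_{j=0}^{q-1}\sigma(s+jp/q)=\sigma(qs)$ now gives
$$H'(qs)=\sum_{j=0}^{q-1}\psi(s+jp/q),\qquad\text{whereas}\qquad L(s)=\sum_{j=0}^{q-1}\psi(s+j\rho).$$
Since $0\le j\rho-jp/q<\theta$, the difference is at most
$$\sum_j|d\psi|\big((s+jp/q,\ s+jp/q+\theta]\big)\le\xi\big((qs,qs+1/m]\big).\qquad\square$$

**Lemma 2.** *Let $D(s)=\lambda([s,s+\theta])$ and $C=2e^{6V}$. If $|s-s'|\le1/q$, then*
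$$D(s')\le C\,e^{m(H(qs')-H(qs))}D(s). \tag{2}$$
*Consequently, for all $u,u'$,*
$$\nu([u',u'+1/m])\le C\,e^{m(H(u')-H(u))}\,\nu([u,u+1/m]). \tag{3}$$

*Proof.* By Lemma 1 and (1), $L(s)$ differs from $m(H(qs+1/m)-H(qs))$ by at most $2\xi((qs,qs+1/m])$. Summing along an orbit of $g$ gives
$$\big|\log(g^r)'(\varphi(s))-m\big(H(qs+r/m)-H(qs)\big)\big|\le4V$$
for integers $0\le r\le2m$. By inversion it also holds for $-2m\le r<0$. Integrating $(g^r)'$ over $[\varphi(s),\varphi(s+\theta)]$, and using the Lipschitz bound on $H$, we get
$$D(s+r\theta)\le e^{5V}e^{m(H(qs+r/m)-H(qs))}D(s).$$

Take $r=\lfloor(s'-s)/\theta\rfloor$. Then $|r|,|r+1|\le2m$ and $D(s')\le D(s+r\theta)+D(s+(r+1)\theta)$. This proves (2).

For (3), we may assume $|u-u'|\le1$. Apply (2) with $s=(u+l)/q$ and $s'=(u'+l)/q$, and sum over $l$. $\square$

A Möbius map $F$ satisfies $F'(x)F'(y)=\big((F(y)-F(x))/(y-x)\big)^2$. The next lemma says that $g$ almost does. This is the form in which we use the decay of the Schwarzian.

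**Lemma 3.** *Let $u<v$. Suppose that $[u,v+1/m]$ has length less than $1$ and contains no $t_i$ mod $1$. For $l\in\mathbb Z$ put $J_l=\varphi([u+l,v+l]/q)$. Then*
$$\Big|L\Big(\frac{u+l}q\Big)+L\Big(\frac{v+l}q\Big)-2\log\frac{|g(J_l)|}{|J_l|}\Big|\le\kappa^2\Delta .$$

*Proof.* The quantity
$$S(F,[x,y])=\log\frac{F'(x)F'(y)(y-x)^2}{(F(y)-F(x))^2}$$
is additive under composition. On an interval $J$ without breaks, $f$ has the form $A-Be^{-\kappa x}$. So $S(f,J)=2\log(z/\sinh z)$ with $z=\kappa|J|/2$, and $|S(f,J)|\le\kappa^2|J|^2$.

For $0\le j<q$ we have
$$f^j(J_l)\subset\varphi\big(([u,v+1/m]+l+jp)/q\big).$$
These intervals are disjoint mod $1$, contain no breaks, and have length at most $\Delta$. Sum over $j$. $\square$

## 3. The limit problem

**Proposition 4.** *Take a sequence of levels, in which $\rho$ may vary, with $m_k\to\infty$, $\Delta_k\to0$, $t^k\to t$ and $\nu_k\to\nu$ weakly. Let $H=H_{t,\nu}$.*

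* **(E1)** *$H$ attains its maximum at every point of $\operatorname{supp}\nu$.*
* **(E2)** *If $z$ is an atom of $\nu$ different from all $t_i$, then $H'(z-)+H'(z+)=0$.*
* **(E3)** *If $t_i^k=z$ for all $i$ and $k$, then $z\notin\operatorname{supp}\nu$.*

*Proof.* Write $H_k=H_{t^k,\nu_k}$. Then $H_k\to H$ uniformly. If $u$ is neither an atom of $\nu$ nor one of the $t_i$, then $H_k'(u)\to H'(u)$ and $\xi_k((u,u+1/m_k])\to0$.

**(E1)** Let $A$ be a closed arc on which $H\le\max H-2\chi$, where $\chi>0$. Cover $A$ by at most $m_k+1$ intervals of length $1/m_k$ with left endpoints in $A$. Apply (3) with $u$ a maximum point of $H$. For large $k$ we get
$$\nu_k(A)\le(m_k+1)Ce^{-\chi m_k}\to0.$$
So $\nu$ vanishes on the interior of $A$.

**(E2)** Choose $u<z<v$ close to $z$ and not atoms of $\nu$. By Lemmas 1 and 3, the ratios $|g(J_l)|/|J_l|$ converge to $\exp\frac12(H'(u)+H'(v))$, uniformly in $l$. Hence so does
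$$\frac{\sum_{l=0}^{q-1}|g(J_l)|}{\sum_{l=0}^{q-1}|J_l|}=\frac{\nu_k([u,v]+1/m_k)}{\nu_k([u,v])}.$$
Numerator and denominator both tend to $\nu([u,v])>0$. Thus $H'(u)+H'(v)=0$. Now let $u,v\to z$.

**(E3)** We use only (E1), (3) and the definition of $H_k$. These are invariant under translations and reflections of $\mathbb T$, up to enlarging $C$. So let $z=0$, and suppose that $0\in\operatorname{supp}\nu$.

By (1), $H$ is concave on $[0,1]$. By (E1), it is maximal at both endpoints. So $H$ is constant and $\nu=\delta_0$.

After reflecting and passing to a subsequence, we may assume $\nu_k([0,\frac12])\ge\frac12$. Choose $u_k>0$ with $\nu_k([0,u_k])=\frac14$. Then $u_k\to0$. On $[0,\frac12]$ we have
$$H_k'(u)=H_k'(\tfrac12)+\kappa\,\nu_k((u,\tfrac12]),\qquad H_k'(\tfrac12)\to0.$$
So $H_k'\ge-o(1)$ on $[0,\frac12]$, and $H_k'\ge\kappa/5$ on $[0,u_k]$ for large $k$.

Put $B_r=u_k+[r,r+1]/m_k$. The intervals $B_{-r}$ with $1\le r\le\lceil m_ku_k\rceil$ cover $[0,u_k]$. By (3),
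$$\tfrac14\le C\sum_{r\ge1}e^{V-\kappa(r-1)/5}\,\nu_k(B_0).$$
So $\nu_k(B_0)\ge c_0$ for a constant $c_0>0$.

For each fixed $r\ge0$, (3) and $H_k'\ge-o(1)$ give $\nu_k(B_r)\ge c_0/(2C)$ for large $k$. Summing over more than $2C/c_0$ values of $r$ contradicts $\nu_k(\mathbb T)=1$. $\square$

## 4. Two possible points of concentration

Split the indices with $\kappa_i>0$ into two nonempty groups, with sums $\alpha$ and $\beta$. This is where the hypothesis of Theorem A is used. The remaining indices form a third group, possibly empty, with sum $-\omega\le0$. Thus $\alpha+\beta=\kappa+\omega$.

Write $[A,B,O]$ for the point of $\mathbb T^N$ whose coordinates equal $A$, $B$, $O$ on the three groups respectively. Put
$$x=\frac{\alpha\kappa}{2(\alpha+\beta)^2},\qquad y=\frac{\beta\kappa}{2(\alpha+\beta)^2},\qquad \zeta=\frac{\alpha-\beta}{2(\alpha+\beta)},\qquad t^*=[x,-y,0].$$
Then $0<x,y<\frac12$, and
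$$\alpha x-\beta y=\kappa\zeta,\qquad(\alpha+\beta)(x+y)=\frac\kappa2,\qquad \zeta-\tfrac12<-y<0<x<\zeta+\tfrac12. \tag{4}$$

Define two segments in $\mathbb T^N$, parametrized by $\tau\in[0,1]$, and two distinct points of $\mathbb T$:
$$\begin{aligned}
\Gamma_0(\tau)&=\big[\tfrac12+\tau(x-\tfrac12),\ \tfrac12+\tau(\tfrac12-y),\ 0\big],& z_0&=0,\\
\Gamma_1(\tau)&=\big[\zeta+\tau(x-\zeta),\ \zeta-\tau(y+\zeta),\ \zeta-\tau\zeta\big],& z_1&=\zeta+\tfrac12 .
\end{aligned}$$
Both segments have length less than $\frac12$, and $\Gamma_0(1)=\Gamma_1(1)=t^*$.

**Lemma 5.** *Let $w\in\{0,1\}$ and $t\in\Gamma_w$.*

1. *$t_i=z_w$ if and only if $w=0$ and $\kappa_i<0$.*
2. *$G_t'(z_w-)\ge0\ge G_t'(z_w+)$.*
3. *$H_{t,\delta_{z_w}}$ attains its maximum only at $z_w$.*

*Proof.* Part 1 follows from (4) and $0<x,y<\frac12$. Write $t=[A,B,O]$, with the real representatives displayed above.

*Case $w=0$.* By (4),
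$$G_t'(0\pm)=\alpha(A-\tfrac12)+\beta(B-\tfrac12)\mp\frac\omega2=-\tau\omega\zeta\mp\frac\omega2 .$$
Since $|\zeta|<\frac12$, part 2 follows. On $(0,1)$ we have $H_{t,\delta_0}''=\alpha\delta_A+\beta\delta_B$. So $H_{t,\delta_0}$ is convex and nonconstant on $[0,1]$, with equal values at the endpoints. This gives part 3.

*Case $w=1$.* By (4), all $t_i$ lie in $(\zeta-\frac12,\zeta+\frac12)$, and $\sum\kappa_it_i=\kappa\zeta$. Hence
$$G_t'(z_1)=\sum\kappa_i(\tfrac12-z_1+t_i)=0,$$
which gives part 2.

For $|u-\zeta|\le\frac12$ we have $2\gamma(u-t_i)=|u-t_i|-(u-t_i)^2$ and $2\gamma(u-z_1)=\frac14-(u-\zeta)^2$. Therefore
$$2H_{t,\delta_{z_1}}(u)=Q(u)+\text{const},\qquad Q(u)=\sum_i\kappa_i|u-t_i| .$$
The function $Q$ is piecewise linear, and $Q(\zeta\pm\frac12)=\kappa/2$. Its corners lie in $[B,A]$, and there
$$Q(u)\le\alpha(A-u)+\beta(u-B)\le\max(\alpha,\beta)(x+y)<\kappa/2 .$$
This gives part 3. $\square$

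**Lemma 6.** *Let $t\in\Gamma_w$, and let $(t,\nu)$ satisfy (E1) and (E2). Suppose that $\operatorname{supp}\nu$ lies in an open arc $I\ni z_w$ such that $I\setminus\{z_w\}$ contains no $t_i$. (The arc may be the complement of a point.) Then $\nu=\delta_{z_w}$.*

*Proof.* By (1) and Lemma 5(1), $H''\le-\kappa\nu$ on $I$. Let $u\le v$ be the extreme points of $\operatorname{supp}\nu$ in $I$. Both are maxima of the concave function $H|_I$, so $H$ is constant on $[u,v]$. Thus $\nu((u,v))=0$, and $u$ and $v$ are atoms.

Suppose $u\ne z_w$. The case $v\ne z_w$ is symmetric. By (1), $H'(u-)>H'(u+)$, so (E2) gives $H'(u+)<0$. Hence $v=u$ and $\nu=\delta_u$. Now (E2) reads $G_t'(u)=0$.

But $G_t''=-\kappa$ on $I\setminus\{z_w\}$. By Lemma 5(2), $G_t'$ has no zero there. This is a contradiction. $\square$

By Lemma 5(1) and compactness, there are disjoint closed arcs $I_w$ centred at $z_w$ such that $I_w\setminus\{z_w\}$ contains no $t_i$ for any $t\in\Gamma_w$. Lift both arcs into one interval $K\subset\mathbb R$ of length $1$. For a level, define the *cells* and their two distinguished subintervals by
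$$K_l=(K+l)/q,\qquad A_l^w=(I_w+l)/q\qquad(l\in\mathbb Z).$$
Put also
$$E_w=\int\operatorname{dist}(u,z_w)\,d\nu(u)=\int_0^1\operatorname{dist}(qh_b(s),z_w)\,ds ,$$
where distances are taken in $\mathbb T$. For fixed $\rho$ and $q$, this is a continuous function of $b$.

**Proposition 7.** *There are $\varepsilon\in(0,1)$, $\eta,\chi>0$ and $M\geq2$, depending only on $(\kappa_i)$, such that the following holds for $w\in\{0,1\}$ and every level with $m\ge M$ and $\Delta\le1/M$.*

1. *If $\operatorname{dist}(t,\Gamma_w)\le\varepsilon$, then $E_w\ne\eta$.*
2. *If $t=\Gamma_w(0)$, then $E_w<\eta$.*
3. *If $\operatorname{dist}(t,\Gamma_w)\le\varepsilon$ and $E_w\le\eta$, then for every $l$,*
$$\lambda(K_l\setminus A_l^w)\le e^{-\chi m}\lambda(K_l)\le\tfrac13\lambda(K_l).$$

*Proof.* By Lemma 5(3) and compactness, there is $\chi>0$ such that
$$H_{t,\delta_{z_w}}(u)\le H_{t,\delta_{z_w}}(z_w)-4\chi\qquad(t\in\Gamma_w,\ u\notin\operatorname{int}I_w).$$
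Fix $\eta=\chi/\kappa$, and require $\varepsilon\le\chi/V$. Since $\gamma$ is $\frac12$-Lipschitz,
$$|H_{t,\nu}-H_{t',\delta_{z_w}}|\le\tfrac12V\operatorname{dist}(t,t')+\tfrac12\kappa E_w.$$
So every pair $(t,\nu)$ with $\operatorname{dist}(t,\Gamma_w)\le\varepsilon$ and $E_w\le\eta$ satisfies
$$H_{t,\nu}(u)\le H_{t,\nu}(z_w)-2\chi\qquad(u\notin\operatorname{int}I_w). \tag{5}$$

*Part 1.* Suppose it fails for all $\varepsilon$ and $M$. Then we obtain a limit $(t,\nu)$ as in Proposition 4, with $t\in\Gamma_w$ and $E_w=\eta$. By (5) and (E1), $\operatorname{supp}\nu\subset\operatorname{int}I_w$. Lemma 6 gives $\nu=\delta_{z_w}$, so $E_w=0$. This is a contradiction.

*Part 2.* Suppose it fails for all $M$. Then we obtain a limit with $t^k=t=\Gamma_w(0)$ and $E_w\ge\eta$. Put $z=z_w+\frac12$. Every $t_i$ equals $z$ or $z_w$.

We claim that $z\notin\operatorname{supp}\nu$. If $w=1$ or $\omega=0$, this is (E3). Otherwise $H'$ jumps at $z$ by at least $\alpha+\beta-\kappa=\omega>0$. So $z$ is not a maximum of $H$, and (E1) applies.

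Lemma 6 with $I=\mathbb T\setminus\{z\}$ gives $E_w=0$, again a contradiction.

*Part 3.* Cover $K_l\setminus A_l^w$ by at most $m+2$ intervals $[s',s'+\theta]$ with $s'\in K_l$ and $qs'\notin\operatorname{int}I_w$ mod $1$. Let $s=(z_w+l)/q$, where $z_w$ is lifted to $K$. If $M$ is large, then $[s,s+\theta]\subset K_l$. By (2) and (5),
$$\lambda(K_l\setminus A_l^w)\le(m+2)Ce^{-2\chi m}\lambda(K_l).$$
It remains to enlarge $M$. $\square$

## 5. Proof of Theorem A

We prove a more precise statement, with $\varepsilon$ and $M$ as in Proposition 7.

**Theorem 8.** *Let $\rho$ be irrational, and let $d\in\mathbb R^N$ have distinct coordinates mod $1$. Suppose there are coprime pairs $(p_j,q_j)$ with $q_j\to\infty$ and*
$$m_j:=\frac1{q_j(q_j\rho-p_j)}\ge M,\qquad \operatorname{dist}(q_jd,t^*)\le\varepsilon/2 .$$
*Then there is a continuum of maps $f_b$ with signature $(\rho,d)$ such that the conjugacy between any two of them has a finite nonzero derivative at no point. If moreover $m_j/\log q_j\to\infty$, then none of these conjugacies is Hölder.*

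*Proof.* For our fixed $\rho$, the family $(\varphi_b)$ is compact, hence equicontinuous. After passing to a subsequence, we may assume that $q_{j+1}\ge2q_j/\varepsilon$, and that the level $(\rho,b,p_j,q_j)$ has $\Delta\le1/M$ for all $j\geq1$ and all $b$. Write $E^j_w(b)$ for the quantity $E_w$ of this level.

**Step 1: every sequence of choices is realized.** Let $(w_j)\in\{0,1\}^{\mathbb N}$. Define bounded open sets
$$U_0=\{b:|b-d|<3\},\qquad U_k=\{b\in U_{k-1}:E^k_{w_k}(b)<\eta\}.$$
We claim that the Brouwer degree $\deg(\Sigma,U_k,d)$ equals $1$ for all $k$. For $k=0$ this follows from $|\Sigma(b)-b|\le1$, by the linear homotopy to the identity.

Let $k\ge1$. Consider the path in $\mathbb T^N$ that goes straight from $q_kd$ to $t^*$, and then along $\Gamma_{w_k}$ to $\Gamma_{w_k}(0)$. It has length at most $1$. Lift it under multiplication by $q_k$ to a path $d(\tau)$ in $\mathbb R^N$, $0\le\tau\le1$, with $d(0)=d$. Then $|d(\tau)-d|\le1/q_k$.

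For every $j\le k$, the point $q_jd(\tau)$ stays within $\varepsilon$ of $\Gamma_{w_j}$. For $j=k$ this holds by construction. For $j<k$ it holds because
$$\operatorname{dist}(q_jd(\tau),t^*)\le\varepsilon/2+q_j/q_k\le\varepsilon .$$

So if $\Sigma(b)=d(\tau)$, then $|b-d|\le2$, and Proposition 7(1) gives $E^j_{w_j}(b)\ne\eta$ for all $j\le k$. Hence $b\notin\partial U_{k-1}\cup\partial U_k$. By Proposition 7(2), every solution of $\Sigma(b)=d(1)$ in $U_{k-1}$ lies in $U_k$. Homotopy invariance and excision give
$$\deg(\Sigma,U_k,d)=\deg(\Sigma,U_k,d(1))=\deg(\Sigma,U_{k-1},d(1))=\deg(\Sigma,U_{k-1},d).$$
This proves the claim.

The compact sets $\Sigma^{-1}(d)\cap\overline{U_k}$ are therefore nonempty and nested. A point $b$ in their intersection satisfies
$$\Sigma(b)=d,\qquad E^j_{w_j}(b)\le\eta\quad\text{for all }j. \tag{6}$$
The $b_i$ are distinct mod $1$ because the $d_i$ are. So $f_b$ has exactly the prescribed breaks and signature.

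**Step 2: different choices give singular conjugacies.** Take a continuum of sequences, any two of which differ at infinitely many places. For each, choose a parameter satisfying (6). Let $b$ and $b'$ correspond to two of them, $(w_j)$ and $(w_j')$. The conjugacy from $f_b$ to $f_{b'}$ is $\Phi=\varphi_{b'}\circ h_b$.

Let $j$ be an index with $w_j\ne w_j'$. Using the cells of the $j$-th level, put
$$X_l=\varphi_b(K_l),\qquad Y_l=\varphi_b\big(A_l^{w_j'}\big)\subset X_l .$$
Since $A_l^0$ and $A_l^1$ are disjoint, Proposition 7(3), applied to $b$ and to $b'$, gives
$$\frac{|Y_l|}{|X_l|}\le e^{-\chi m_j}\le\frac13,\qquad\frac{|\Phi(Y_l)|}{|\Phi(X_l)|}\ge\frac23 . \tag{7}$$

Suppose that $\Phi$ has a finite nonzero two-sided derivative at a point $x_0$. For each such $j$, choose $l$ with $x_0\in X_l$. Then $|X_l|\to0$ as $j\to\infty$, and on $X_l$
$$\Phi(s)=\Phi(x_0)+\Phi'(x_0)(s-x_0)+o(|X_l|).$$
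So the two ratios in (7) differ by $o(1)$, a contradiction. In particular $f_b\ne f_{b'}$. Since $\Phi$ is monotone, we also get $\Phi'=0$ almost everywhere.

Finally, suppose that $\Phi$ is Hölder with exponent $r>0$. Summing over $q_j$ consecutive cells, (7) gives
$$\tfrac23\le\sum_l|\Phi(Y_l)|\le\text{const}\cdot q_j\,e^{-r\chi m_j}.$$
This is impossible if $m_j/\log q_j\to\infty$. $\square$

*Proof of Theorem A.* Let $\rho=[0;a_1,a_2,\dots]$ have convergents $p_n/q_n$, with $q_0=1$. For even $n$,
$$0<q_n(q_n\rho-p_n)<1/a_{n+1}.$$

*Part 1.* For almost every $\rho$ we have $\log q_n=O(n)$ [Kh, Theorem 31]. The Borel–Bernstein theorem [Kh, Theorem 30] says that $a_{n+1}\ge T_n$ holds infinitely often for almost every $\rho$ if $\sum1/T_n=\infty$, and for almost no $\rho$ otherwise. Apply it first with $T_n=n^2$. Then apply it with $T_n=n\log n$ for even $n$ and $T_n=n^2$ for odd $n$. It follows that, for almost every $\rho$, we have $a_{n+1}\ge n\log n$ for infinitely many even $n$. Along these $n$, $m/\log q_n\to\infty$.

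Fix such a $\rho$. By Weyl's theorem, the multiples of $d$ by any given sequence of distinct integers are equidistributed in $\mathbb T^N$ for almost every $d$. So for almost every $d$, a subsequence of these $q_n$ satisfies all the hypotheses of Theorem 8. The hypotheses define a Borel set of pairs $(\rho,d)$. By Fubini's theorem it has full measure.

*Part 2.* Choose a large prime $P>N$ and a point $d\in P^{-1}\mathbb Z^N$ within $\varepsilon/2$ of $t^*$, with distinct coordinates mod $1$. Let $a\ge M$ be a multiple of $P$, and let $\rho=[0;a,a,\dots]$. Then $q_{n+1}\equiv q_{n-1}\pmod P$. So $q_nd\equiv d\pmod{\mathbb Z^N}$ for all even $n$, and Theorem 8 applies.

*Other conjugacies.* Any $C^1$ conjugacy preserves orientation, since $\rho\not\equiv-\rho$ mod $1$. It also maps break points to break points. In the linearizing coordinates it is therefore a rotation preserving the set $\{d_i\}$. For almost every $d$, and for the $d$ of part 2, only the identity does so. A $C^1$ conjugacy would thus equal $\Phi$, which is singular. $\square$

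## 6. Proof of Theorem B

This section is independent of §§2–5 and has its own notation. We renormalize by inducing on one interval for each break, in the manner of Ferenczi–Zamboni [FZ], and we work modulo Möbius changes of coordinates.

### Coordinates

Let $J_0,J_1$ be two copies of $[0,\infty]$, and let $\sigma,\tau$ be permutations of $\{0,1\}$. Given positive numbers $x_i,p_i,q_i$, consider the exchange on $J_0\sqcup J_1$ whose branches on $J_i$ are
$$F_i:[0,1]\to[x_{\sigma i},\infty]\subset J_{\sigma i},\qquad F_i(z)=x_{\sigma i}\Big(1+\frac{p_iz}{1-z}\Big),$$
$$G_i:[1,\infty]\to[0,x_{\tau i}]\subset J_{\tau i},\qquad G_i(z)=x_{\tau i}\Big(1+\frac{q_i}{z-1}\Big)^{-1}.$$
These are the general increasing Möbius maps between the stated intervals.

Suppose $\sigma=\mathrm{id}$ and $\tau$ is the transposition. Glue $\infty\in J_i$ to $0\in J_{1-i}$ by $G_iF_i^{-1}$. This gives a circle on which the exchange is a piecewise Möbius homeomorphism, with breaks only at the two gluing points. The ratios of right to left derivatives there are
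$$c_i=\frac{(F_{\tau i}G_i)'(1)}{(G_{\sigma i}F_i)'(1)}=\frac{p_i\,p_{\tau i}\,x_{\sigma i}\,x_{\tau i}}{q_i\,q_{\sigma i}}. \tag{8}$$

**Move A** is defined when both $x_i<1$. Take the first return to the union of the intervals $[x_i,\infty]\subset J_i$, and rescale by $z\mapsto(z-x_i)/(1-x_i)$. The new branches are $F_i$ and $F_{\tau i}G_i$, and the new permutations are $(\sigma,\sigma\tau)$. Substitution gives
$$x'_{\sigma i}=\frac{p_ix_ix_{\sigma i}}{(1-x_i)(1-x_{\sigma i})},\qquad p_i'=\frac1{x_i},\qquad q_i'=\frac{q_i}{(1-x_i)(1-x_{\tau i})}.$$

**Move B** is defined when both $x_i>1$. It is move A conjugated by $z\mapsto1/z$, which inverts $x$ and swaps $p\leftrightarrow q$ and $\sigma\leftrightarrow\tau$. The new permutations are $(\sigma\tau,\tau)$, and
$$x'_{\tau i}=\frac{(x_i-1)(x_{\tau i}-1)}{q_i},\qquad q_i'=x_i,\qquad p_i'=\frac{p_ix_ix_{\sigma i}}{(x_i-1)(x_{\sigma i}-1)}.$$

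### The operator

Let $\sigma=\mathrm{id}$, let $\tau$ be the transposition, and fix $c_0=c_1=c=k^2$ with $k>0$. By (8), the exchanges admitting move A have coordinates $a_i\in(0,1)$ and $b_i>0$, given by
$$x_i=a_i,\qquad p_i=\frac{b_i(1-a_i)^2}{a_i^2},\qquad q_0=q_1=\frac{(1-a_0)(1-a_1)}k\sqrt{\frac{b_0b_1}{a_0a_1}} .$$
Define $\mathcal R_c$ as move A followed by two moves B. This restores $(\sigma,\tau)$ and preserves the breaks.

After move A we have $x_i=b_i$ and $p_i=1/a_i$. After the first move B we have $q_i=b_i$, $p_i=b_i^2/(a_i(b_i-1)^2)$, and $x_0=x_1=W$, where
$$W=k(b_0-1)(b_1-1)\sqrt{\frac{a_0a_1}{b_0b_1}} . \tag{9}$$
So $\mathcal R_c$ is defined on the open set $\{0<a_i<1<b_i,\ W>1\}$. The last move gives its formula:
$$a_i'=\frac{(W-1)^2}{b_{1-i}},\qquad b_i'=\frac1{a_i}\left(\frac{a_i'}{1-a_i'}\cdot\frac{b_i}{b_i-1}\cdot\frac W{W-1}\right)^2. \tag{10}$$

### The fixed point $P_c$

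For $W\in(1,3]$, the polynomial
$$X^2-(W^2-W+2)X+(W-1)^2$$
is positive at $0$ and equals $-W$ at $1$. So it has roots $0<a<1<b$, and
$$ab=(W-1)^2,\qquad(1-a)(b-1)=W.$$
The point $a_i=a$, $b_i=b$ is then fixed by (10), provided that (9) holds. Condition (9) reads
$$k=\frac{b(1-a)}{a(b-1)}.$$
In this fraction, the numerator and denominator have difference $W(3-W)$ and product $W(W-1)^2$. So the condition is
$$c^{1/4}-c^{-1/4}=\frac{\sqrt W\,(3-W)}{W-1}.$$

On $(1,3]$ the right side has negative derivative and decreases from $+\infty$ to $0$. This defines $W$, and hence the fixed point $P_c$, analytically for $c\ge1$. The value $W=2$ corresponds to $k=2+\sqrt3$, that is, to $c=7+4\sqrt3$.

For $c=1$ we get $a=(\sqrt3-1)^2$ and $b=(\sqrt3+1)^2$. An exchange of translations whose left and right intervals have lengths $1$ and $r$ has $a_i=r^2$ and $b_i=r^2/(1-r)^2$. So $P_1$ is the rigid rotation with $r=\sqrt3-1$.

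### Eigenvalues

Consider tangent vectors at $P_c$ of the form
$$d\log a_i=(-1)^iA,\qquad d\log b_i=(-1)^iB.$$
By (9), $dW=0$ on such vectors. By (10), they form an invariant plane, on which $A'=B$ and
$$B'=-A+\Big(\frac2{1-a}-\frac2{b-1}\Big)B=-A+\frac{2(a+b-2)}W\,B=-A+2(W-1)B .$$
The characteristic polynomial on this plane is
$$X^2-2(W-1)X+1 .$$
For $c>7+4\sqrt3$ we have $1<W<2$, so its roots are non-real and of modulus one.

### Two more fixed points

For $k>2+\sqrt3$ we have $(1-1/k)^2>2/k$. So there are distinct $a_0,a_1\in(0,1)$ with
$$a_0+a_1=(1-1/k)^2,\qquad a_0a_1=1/k^2 .$$
Put $b_i=1/a_{1-i}$. Then $(1-a_0)(1-a_1)=2/k$, and (9) gives $W=2$. Formula (10) gives $a_i'=a_i$ and $b_i'=k^2a_i=b_i$. The two orderings of $a_0,a_1$ give two fixed points different from $P_c$. $\square$
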